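\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\U}{{\rm U}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\ib}{\mathbf i}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
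\newcommand{\De}{\Delta}
\newcommand{\ka}{\kappa}
\newcommand{\ze}{\zeta}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{\Large\bf Completeness of the Bethe ansatz for Yangians\\
and orthosymplectic super-Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the action of the transfer matrices with a regular twist on every
finite-dimensional irreducible representation of the Yangian of a simple Lie algebra
or of the Lie superalgebra $\osp_{N|2m}$ with $N\geqslant 3$. Each weight space is
identified with an explicit space of rational functions modulo the Bethe equations.
No further genericity is assumed, so that singular solutions and Jordan blocks are
included. For simple Lie algebras we also find the spectrum, with multiplicities, for
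periodic boundary conditions. As an application, we produce an irreducible representation
of $\Y(\sll_5)$ whose spectrum is degenerate for every regular twist.
\end{abstract}

\section{Introduction}\label{sec:int}

Let $\g$ be a complex simple Lie algebra or the Lie superalgebra $\osp_{N|2m}$ with
$N\geqslant 3$. The finite-dimensional irreducible representations of the Yangian
$\Y=\Y(\g)$ are now classified. For Lie algebras this is due to Drinfeld~\cite{dr}.
The orthosymplectic classification was conjectured by Molev and Ragoucy~\cite{mr} in
type $B$ and by Molev~\cite{md} in type $D$, and it was recently proved by Huang and
Lu~\cite{hl}. Each of these representations is the space of states of an integrable spin
chain, whose Hamiltonians are the coefficients of the transfer matrices. Our goal is to
describe their action in terms of the highest weight.

Let $\al_i$, $i\in I$, be the simple roots of $\g$. In the super case we take the standard
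system, which has exactly one odd root. Set
\[
b_{ij}=\tfrac12(\al_i,\al_j),\qquad \ze_{ij}(u)=\frac{u-b_{ij}}{u+b_{ij}}.
\]
A finite-dimensional irreducible representation $V=L(\Psi)$ is determined by its highest
weight $\Psi=(\Psi_i(u))_{i\in I}$, a tuple of rational functions. We denote by $\la$ the
$\g$-weight of its highest vector. A {\em twist} $q$ is a character $\mu\mapsto q^\mu$ of
the weight lattice. We put $q_i=q^{\al_i}$ and call $q$ {\em regular} if $q^\al\ne 1$ for
all roots $\al$. The transfer matrices $t(u)$ with the twist $q$ are recalled in
Sec.~\ref{sec:def}. We write $t(u\,|\,\Phi)$ for the eigenvalue of $t(u)$ on a highest
vector of weight $\Phi$.

Fix $\be=\al_{i_1}+\dots+\al_{i_d}$ and introduce variables $x_1,\dots,x_d$, where $x_r$
has {\em colour} $i_r$. The Bethe ansatz (see \cite{ow,aa}) predicts that the eigenvalues
of $t(u)$ on the weight space $V_{\la-\be}$ are the series $t(u\,|\,\Psi^x)$ with
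\[
\Psi^x_j(u)=\Psi_j(u)\prod_{r=1}^d\ze_{j i_r}(u-x_r),
\]
where the {\em roots} $x_r$ satisfy the {\em Bethe equations}
\begin{equation}\label{bae}
B_r:=q_{i_r}^{-1}\,\Psi_{i_r}(x_r)\prod_{s\ne r}\ze_{i_ri_s}(x_r-x_s)=1,
\qquad r=1,\dots,d.
\end{equation}
The completeness problem asks which configurations of roots actually occur, and with what
multiplicities. Equations \eqref{bae} alone cannot answer this, since roots may collide
and $B_r$ may take the form $0/0$. Some of these singular configurations belong to the
spectrum and some do not.

The answer will be given in terms of the following functions. For any sequence
$\ib=(i_1,\dots,i_d)$ with $\sum\al_{i_r}=\be$ and any $0\leqslant k\leqslant d$ set
\begin{equation}\label{gens}
\{p\}_{\ib,k}=\Sym\Big(p(x_1,\dots,x_d)\,\Psi_{i_1}(x_1)\cdots\Psi_{i_k}(x_k)\,
\Omega_\ib\Big),\qquad
\Omega_\ib=\prod_{r<s}\frac{x_r-x_s-b_{i_ri_s}}{x_r-x_s}.
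\end{equation}
Here $\Sym$ is the sum over permutations of the variables of each colour, taken with signs
for the odd colour. For different $\ib$, the variables of a given colour are identified in
their order of appearance. With $\ib$ and the polynomial $p$ arbitrary, define
\[
\Mc_\be={\rm span}\big\{\{p\}_{\ib,k}\ \big|\ k\leqslant d\big\},\qquad
\Rc_\be(q)={\rm span}\big\{\{p\,(B_d-1)\}_{\ib,k}\ \big|\ k<d\big\}.
\]
Then $\Rc_\be(q)\subset\Mc_\be$. Both spaces are finitely generated modules over the
algebra $\La_\be$ of polynomials symmetric in the variables of each colour. Put
$\Zc_\be(q)=\Mc_\be/\Rc_\be(q)$.

\begin{thm}\label{thm:main}
For any regular twist $q$ there is an isomorphism $V_{\la-\be}\cong\Zc_\be(q)$ under which
every transfer matrix $t(u)$ acts as multiplication by $t(u\,|\,\Psi^x)$.
\end{thm}

Thus $\La_\be$ acts on $V_{\la-\be}$. The products $\prod_{i_r=i}(u-x_r)$ play the role of
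the Baxter operators. A point $x$ of ${\rm Spec}\,\La_\be$ is a multiset of coloured roots,
and we denote the corresponding generalized eigenspace by $V_x$. Attach a quiver to $x$ by
drawing an arrow $r\to s$ whenever $x_s=x_r+b_{i_ri_s}$ and $b_{i_ri_s}\ne0$. Call $x$
{\em admissible} if there are no arrows, the roots of each colour are distinct, and no
$x_r$ is a zero or pole of $\Psi_{i_r}$.

\begin{cor}\label{cor:adm}
Let $q$ be regular.
\begin{enumerate}
\item[\rm(i)] If $x$ is admissible, then $V_x$ is isomorphic to the local algebra of the
system \eqref{bae} at $x$. In particular, every admissible solution is isolated and gives
exactly one eigenvector of $\La_\be$, up to a factor.
\item[\rm(ii)] If the quiver of $x$ has no oriented cycles, then the $\La_\be$-module $V_x$
is cyclic.
\end{enumerate}
\end{cor}

For periodic boundary conditions, that is, for $q=1$, the transfer matrices commute with
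$\g$. It is then enough to consider the subspaces $V^+_\mu$ of $\g$-singular vectors of
weight $\mu$.

\begin{thm}\label{thm:per}
Let $\g$ be a simple Lie algebra and let $\mu=\la-\be$ be dominant. Then $\Zc_\be(1)$ is
finite-dimensional. The joint eigenvalues of the periodic transfer matrices on $V^+_\mu$,
listed with algebraic multiplicities, are the series $t(u\,|\,\Psi^x)$, where each point
$x$ is taken $\dim\Zc_\be(1)_x$ times.
\end{thm}

Spin chains on irreducible modules have been expected to be {\em perfectly integrable}
\cite{lu}, which requires the transfer matrices to have a cyclic vector. This is false
in general.

\begin{thm}\label{thm:deg}
There is a finite-dimensional irreducible representation $V$ of $\Y(\sll_5)$ such that for
every regular twist the transfer matrices have a joint eigenspace of dimension at least two
in $V^*$. Hence they have neither simple spectrum nor a cyclic vector in $V$.
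\end{thm}

To our knowledge, completeness theorems for XXX chains which allow non-generic parameters
were previously confined to special modules, mostly in type $A$. The principal results are
those of Mukhin, Tarasov and Varchenko~\cite{mtv1,mtv2} and of Chernyak, Leurent and
Volin~\cite{clv} on tensor products of vector representations of $\gl_n$ and $\gl_{m|n}$.
For Gaudin models all simple Lie algebras are covered by \cite{ffr,ry}. For quantum affine
algebras, the form of the eigenvalues was established by Frenkel and Hernandez~\cite{fh},
and the Bethe equations were derived as necessary conditions in \cite{fjmm2}. For modules
arising from quiver varieties see also \cite{ao}.

The closest precedent for our method is the work of Feigin, Jimbo, Miwa and
Mukhin~\cite{fjmm1} on Fock modules over quantum toroidal $\gl_1$. The idea of taking the
quotient of a shuffle bimodule by twisted commutators is theirs. The use of iterated
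residues in Proposition~\ref{prop:real} follows the shuffle algebra literature;
cf.~\cite{en,ne}. What allows us to treat all irreducible modules and all transfer
matrices is the identification of the bimodule with $V\ot\Y^-$, combined with the Gauss
decomposition of the monodromy matrix.

Theorem~\ref{thm:main} is proved in Sec.~\ref{subsec:pf}. In Sec.~\ref{sec:sol} we derive
Corollary~\ref{cor:adm} and show that admissible solutions suffice for generic vector
chains of type $B(n,m)$. Theorems~\ref{thm:per} and \ref{thm:deg} are proved in
Secs.~\ref{sec:per} and \ref{sec:deg}.

\section{Definitions and preliminaries}\label{sec:def}

The Yangian $\Y$ has Drinfeld generators $e_{ir},f_{ir},\ka_{ir}$ with $i\in I$ and
$r\geqslant0$. Set $\ka_i(u)=1+\sum_r\ka_{ir}u^{-r-1}$. For a polynomial
$p(x)=\sum_r p_rx^r$ write $f_i[p]=\sum_r p_rf_{ir}$, and define $e_i[p]$ in the same way.
The $\ka_{ir}$ commute with each other, and
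\begin{align}
\big[e_i[p],f_j[p']\big]&=\delta_{ij}\,\res_u\ p(u)\,p'(u)\,\ka_i(u),\label{ef}\\
\ka_i(u)\,f_j[p]&=f_j\big[p(x)\,\ze_{ij}(u-x)\big]\,\ka_i(u).\label{kf}
\end{align}
Relation \eqref{kf} holds for $e_j$ with $\ze_{ij}$ replaced by its inverse. Brackets
between elements denote super-commutators, rational functions are expanded in $u^{-1}$,
and $\res_u$ is the coefficient of $u^{-1}$. We will not need the remaining relations.

Let $\Y^+,\Y^-$ and $\Y^0$ be the subalgebras generated by the $e_{ir}$, $f_{ir}$ and
$\ka_{ir}$, respectively, and let $\g=\n_-\oplus\h\oplus\n_+$. The generators with $r=0$
generate $\U(\g)$. Assigning degree $r$ to $e_{ir},f_{ir},\ka_{ir}$ defines a filtration of
$\Y$. By the Poincar\'e--Birkhoff--Witt theorem, $\gr\Y=\U(\g[t])$ as Hopf superalgebras,
with $\gr\Y^\pm=\U(\n_\pm[t])$ and $\gr\Y^0=\U(\h[t])$.

A {\em highest vector} $\xi$ of weight $\Psi$ is killed by all $e_{ir}$ and satisfies
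$\ka_i(u)\xi=\Psi_i(u)\xi$. We take it to be even. The tensor product of two highest
vectors is a highest vector, and their weights multiply.

For $\osp_{N|2m}$ we regard $\Y$ as the quotient of the extended Yangian of \cite{mr,md} by
the relation $c(u)=1$. Its generator matrix $T(u)=[t_{ab}(u)]$ has the coproduct
\begin{equation}\label{cop}
\De\big(t_{ab}(u)\big)=\sum_c t_{ac}(u)\ot t_{cb}(u).
\end{equation}
The Drinfeld generators are constructed from the Gauss decomposition of $T(u)$ in
\cite{mp}. We replace $u$ by $-u$ in that construction, so that the $e_{ir}$ come from the
upper triangular factor. In the notation of \cite{mr} for type $B(n,m)$, the function
$\Psi_i(u)$ is then $\la_{i+1}(-u)/\la_i(-u)$, up to a shift of $u$ depending only on $i$.

Since the matrix $[b_{ij}]$ is invertible, \eqref{kf} shows that some linear combination
$D$ of the elements $\ka_{i1}-\ka_{i0}^2/2$ satisfies
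\[
[D,f_j[p]]=f_j[xp],\qquad [D,e_j[p]]=-e_j[xp]\qquad\text{for all }j.
\]
Its coproduct has the form
\begin{equation}\label{copD}
\De(D)=D\ot1+1\ot D+\sum_{\al>0}c_\al\,e_\al\ot f_\al
\end{equation}
with root vectors $e_\al\in\n_+$ and $f_\al\in\n_-$. For Lie algebras we use the coproduct
opposite to that of \cite{gnw}. Then $c_\al$ is the height $\hgt\al$, provided that
$(e_\al,f_\al)=1$. For $\osp_{N|2m}$ the element $D$ is, modulo $\h$, a combination of the
coefficients of $u^{-2}$ in the logarithms of the diagonal Gaussian generators. These
coefficients are
\[
t^{(2)}_{aa}-\tfrac12\big(t^{(1)}_{aa}\big)^2-\sum_{b<a}t^{(1)}_{ab}t^{(1)}_{ba},
\]
and so \eqref{copD} follows from \eqref{cop}.

By commuting $\De(D)$ repeatedly with the primitive elements $f_{i0}$ and $e_{i0}$, and
using $\ka_{ir}=[e_{i0},f_{ir}]$, we get
\begin{equation}\label{coid}
\De(\Y^-)\subset\Y\ot\Y^-,\qquad \De(\Y^+)\subset\Y^+\ot\Y,\qquad
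\De(\Y^0)\subset\Y\ot\Y^-\Y^0.
\end{equation}
Hence for any vector $w$ in any $\Y$-module we have
\begin{equation}\label{top}
\De(e_{ir})(\xi\ot w)=\xi\ot e_{ir}w,\qquad
\De\big(\ka_i(u)\big)(\xi\ot w)=\Psi_i(u)\,\xi\ot\ka_i(u)w.
\end{equation}
For the second relation, \eqref{coid} and a comparison of weights show that the left hand
side is $\xi\ot y(u)w$ for a series $y(u)$ over $\Y^0$. This series is identified by taking
$w$ to be an arbitrary highest vector.

By a {\em monodromy matrix} we will mean any square matrix $T(u)=[t_{ab}(u)]$ over
$\Y[[u^{-1}]]$ with constant term $1$ which satisfies \eqref{cop}, and whose indices carry
parities $\bar a$ and weights $\mu_a$ such that $t_{ab}(u)$ has parity $\bar a+\bar b$ and
weight $\mu_a-\mu_b$. This includes the generator matrix of the orthosymplectic Yangian and
all matrices obtained from it by fusion. For Lie algebras it includes the universal
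$R$-matrix evaluated in any finite-dimensional auxiliary module. The associated
{\em transfer matrix} is
\[
t(u)=\sum_a(-1)^{\bar a}\,q^{\mu_a}\,t_{aa}(u).
\]

\section{Transfer matrices with a regular twist}\label{sec:tw}

By \eqref{coid}, the space $V\ot\Y^-$ is a $\Y^-$-bimodule. The left action is given by
$\De$, and the right action is multiplication in the second factor. For
$p=p_1(x_1)\cdots p_d(x_d)$ set
\[
[p]_{\ib,k}=\De\big(f_{i_1}[p_1]\cdots f_{i_k}[p_k]\big)
\big(\xi\ot f_{i_{k+1}}[p_{k+1}]\cdots f_{i_d}[p_d]\big),
\]
and extend this notation to all polynomials by linearity. For $a,a'\in\Y^-$ of definite
weights, the vector $\De(a)(\xi\ot a')$ equals $a\xi\ot a'$ plus terms whose first factor
has a higher weight. Therefore, the vectors $[p]_{\ib,k}$ span the weight space
$(V\ot\Y^-)_{\la-\be}$.

\begin{prop}\label{prop:real}
The assignment $\tau:[p]_{\ib,k}\mapsto\{p\}_{\ib,k}$ defines an isomorphism
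$(V\ot\Y^-)_{\la-\be}\to\Mc_\be$.
\end{prop}

\begin{proof}
Let $M\cong\Y^-\ot\Y^0$ be the quotient of $\Y$ by the left ideal generated by the
$e_{ir}$. It is a $(\Y,\Y^0)$-bimodule, and we regard $V\ot\Y^-$ as a subspace of $V\ot M$.
By \eqref{kf} and \eqref{top},
\begin{equation}\label{kact}
\De\big(\ka_j(u)\big)\,[p]_{\ib,k}=\big[p\,\Psi^x_j(u)\big]_{\ib,k}\,\ka_j(u).
\end{equation}
Now apply $\De(e_{jn})$ to $\eta=[p]_{\ib,k}$ and move it to the right by using
\eqref{ef}, \eqref{kf} and \eqref{top}. The result is
\begin{equation}\label{eact}
\De(e_{jn})\,\eta=\partial_{j,n}\eta+\sum_{l\geqslant0}(\partial_{j,n-l-1}\eta)\,\ka_{jl}.
\end{equation}
Here, for any $n\in\ZZ$, the vector $\partial_{j,n}\eta$ is a sum over the positions $r$
with $i_r=j$. The $r$-th term is obtained by deleting the $r$-th letter and replacing $p$ by
\[
\pm\res_{x_r}\ x_r^n\,p\,\Psi_j(x_r)\prod_{s>r}\ze_{ji_s}(x_r-x_s).
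\]
The factor $\Psi_j(x_r)$ is omitted if $r>k$, and the sign comes from moving $e_{jn}$ past
the first $r-1$ letters. As $1,\ka_{j0},\ka_{j1},\dots$ are linearly independent,
\eqref{eact} shows that all $\partial_{j,n}$ are well-defined operators on $V\ot\Y^-$.

Apply $d$ such operators, with a sequence of colours $\mathbf j$ of total weight $\be$.
We claim that
\begin{equation}\label{iter}
\partial_{j_1,n_1}\cdots\partial_{j_d,n_d}\,[p]_{\ib,k}
=\pm\Big(\res_{x_1}\cdots\res_{x_d}\ x_1^{n_1}\cdots x_d^{n_d}\,
\frac{\{p\}_{\ib,k}}{\Omega_{\mathbf j}}\Big)\,\xi\ot1,
\end{equation}
where $x_r$ has colour $j_r$, the function is expanded for
$1\ll|x_1|\ll\dots\ll|x_d|$, and the sign depends only on $\be$. Indeed, the left hand side
is a sum over the colour-preserving ways of attaching $x_1,\dots,x_d$ to the letters of
$\ib$. A pair $r<s$ contributes $\ze_{j_sj_r}(x_s-x_r)$ if $x_s$ stands to the left of
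$x_r$, and it contributes $1$ otherwise. The product of these factors is the corresponding
term $\Omega_\ib/\Omega_{\mathbf j}$. The signs multiply, up to a constant, to the sign of
the permutation of the odd variables.

A rational function is determined by its Laurent coefficients. Hence \eqref{iter} shows
that $\tau$ is well defined, and that its kernel consists of the vectors killed by all
$d$-fold products of the operators $\partial_{j,n}$. Suppose that $\eta\ne0$ lies in the
kernel, with $d$ minimal. Then $d>0$ and all $\partial_{j,n}\eta$ vanish. By \eqref{eact},
the vector $\eta\in V\ot M$ is killed by all $e_{jn}$, and so by all $e_\al$.

Take the top component of $\eta$ for the filtration of $M$ induced from $\Y$. Then take the
top component of the result for the standard filtration of the enveloping algebra. We get a
nonzero element
\[
\bar\eta\in V\ot{\rm S}(\n_-[t])\subset V\ot{\rm S}\big(\g[t]/\n_+[t]\big)
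\]
which is killed by $\n_+$. The terms of $e_\al\bar\eta$ which involve $\h[t]$ give
\[
\sum_{l\geqslant0}\frac{\partial\bar\eta}{\partial(f_\al t^l)}\cdot[e_\al,f_\al]\,t^l=0.
\]
Since $[e_\al,f_\al]\ne0$, all partial derivatives of $\bar\eta$ vanish. Thus
$\eta=v\ot1$ for some $v\in V_{\la-\be}$. Projecting $M$ onto the trivial module, we find
that $v$ is killed by all $e_{jn}$. This contradicts the irreducibility of $V$.
\end{proof}

Define the {\em twisted commutators} as the vectors
\begin{equation}\label{twc}
q^{-\ga}\,\De(a)\,\eta-(-1)^{\bar a\bar\eta}\,\eta\,a,
\end{equation}
where $a\in\Y^-$ has weight $-\ga$, $\eta\in V\ot\Y^-$, and the bars denote parities. Their
span is unchanged if we allow only the generators $a=f_i[p]$. Moving a letter from the last
position to the first multiplies $\Omega_\ib$ by $\prod_{s<d}\ze_{i_di_s}(x_d-x_s)$. Hence
$\tau$ takes the span of the twisted commutators of weight $\la-\be$ onto $\Rc_\be(q)$.

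\begin{lem}\label{lem:reg}
If $q$ is regular, then $V\ot1$ is a complement to the span of the twisted commutators
in $V\ot\Y^-$.
\end{lem}

\begin{proof}
Regard $\Y\ot\Y^-$ as a $\Y^-$-bimodule with the left action $q^{-\ga}\De(a)$, and let $K$
be its Hochschild chain complex. We will show that the map $\Y\to K$ given by
$y\mapsto y\ot1$ is a quasi-isomorphism. This is a map between bounded below complexes of
free right $\Y$-modules, so it will remain a quasi-isomorphism after tensoring with $V$.
The statement in degree zero is then the lemma.

The filtration of $K$ induced from $\Y$ is exhaustive and bounded below, and so we may pass
to the associated graded complex. This complex computes the homology of the Lie superalgebra
$\n_-[t]$ acting on $\U(\g[t])\ot\U(\n_-[t])$ by the rule \eqref{twc}. With respect to the
standard filtration of the second factor, the leading term of the action of $f_\al t^l$ is
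multiplication by $(q^{-\al}-1)f_\al t^l$. As $q$ is regular, the module is free over
$\U(\n_-[t])$ on the subspace $\U(\g[t])\ot1$. Its homology is therefore this subspace,
placed in degree zero.
\end{proof}

Given a monodromy matrix, arrange its indices in blocks by decreasing height of $\mu_a$.
Write the block Gauss decomposition $T=FHE$, where $F$ is lower unitriangular, $H$ is block
diagonal and $E$ is upper unitriangular. Subscripts $1$ and $2$ will indicate the factors
of $\Y\ot\Y$, so that $\De(T)=T_1T_2$.

\begin{lem}\label{lem:gauss}
The coefficients of the entries of $F$ and $H$ belong to $\Y^-$ and $\Y^0$, respectively.
Moreover,
\begin{equation}\label{gauge}
T_1=\De(F)\,G\,F_2^{-1},
\end{equation}
where $G$ is a block upper triangular matrix with coefficients in $\Y\ot\Y^-$ whose block
diagonal part is $\De(H)H_2^{-1}$.
\end{lem}

\begin{proof}
Let $A$ be the subalgebra generated by $\Y^-$ and the coefficients of $F$. Decompose
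$T_1F_2=F'G$ with $F'$ lower unitriangular and $G$ block upper triangular. Both factors have
coefficients in $\Y\ot A$. Since $\De(T)=F'\cdot GH_2E_2$, the uniqueness of the Gauss
decomposition gives $F'=\De(F)$ and the stated block diagonal part of $G$.

In particular, $\De(A)\subset\Y\ot A$. Hence $\gr A$ is a subalgebra and a left coideal of
the cocommutative Hopf superalgebra $\U(\g[t])$. By the Milnor--Moore theorem,
$\gr A=\U(\mathfrak a)$ for a subalgebra $\mathfrak a\subset\g[t]$. All generators of $A$
have weights of negative height, so that $\mathfrak a\subset\n_-[t]$. Thus
$\gr A=\gr\Y^-$ and $A=\Y^-$.

The same argument applies to the subalgebra generated by $\Y^-\Y^0$ and the coefficients of
$H$, and shows that it equals $\Y^-\Y^0$. These coefficients have weights of height zero,
and so they lie in $\Y^0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:pf}

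By Proposition~\ref{prop:real} and Lemma~\ref{lem:reg}, the map $v\mapsto\tau(v\ot1)$
induces an isomorphism $V_{\la-\be}\to\Zc_\be(q)$. To find the action of $t(u)$, use
\eqref{gauge}. The entry $F_{ab}$ has weight $\mu_a-\mu_b$ and parity $\bar a+\bar b$.
Therefore, modulo twisted commutators in $\Y\ot\Y^-$,
\begin{align*}
t(u)\ot1&=\sum_{a,b}(-1)^{\bar a}q^{\mu_a}\,\De(F_{ab})\,(GF_2^{-1})_{ba}\\
&\equiv\sum_{a,b}(-1)^{\bar b}q^{\mu_b}\,(GF_2^{-1})_{ba}\,(1\ot F_{ab})
=\sum_b(-1)^{\bar b}q^{\mu_b}\,G_{bb}.
\end{align*}
Apply this congruence to $v\ot1$. Identify $\Y^-$ with the Verma module obtained from $M$
by specializing the right action of all $\ka_j(u)$ to $1$. The counit takes $T$, and hence
$H$, to the identity matrix. So $H_2^{-1}$ acts on $v\ot1$ as the identity, and we get
\[
t(u)v\ot1\equiv\De\big(h(u)\big)(v\ot1),\qquad
h(u)=\sum_b(-1)^{\bar b}q^{\mu_b}H_{bb}.
\]
By \eqref{kact}, the operator $\De(y)$ with $y\in\Y^0$ corresponds under $\tau$ to
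multiplication by the value of $y$ at the weight $\Psi^x$. Finally, the entries of $E-1$
kill highest vectors, so that the value of $h(u)$ at any weight $\Phi$ is $t(u\,|\,\Phi)$.
\qed

\begin{remark}
If $\g$ is a simple Lie algebra and $q$ is regular, then the transfer matrices generate the
whole image of $\La_\be$. Indeed, they generate a subalgebra of $\Y$ whose associated graded
algebra is $\U(\h[t])$; see \cite{ir}. Hence the series $h(u)$ generate $\Y^0$, while the
coefficients of the series $\log\Psi^x_j(u)$ generate $\La_\be$.
\end{remark}

\section{Solutions of the Bethe equations}\label{sec:sol}

Fix a point $x$ and let $z_r$ denote the deviation of a variable from the corresponding
root. The completion $\widehat\La$ of $\La_\be$ at $x$ consists of the power series in the
$z_r$ which are invariant under permutations of equal roots of equal colour. The jets of a
polynomial at finitely many points can be prescribed arbitrarily. Hence the completion
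$\widehat\Mc$ is spanned by the expressions \eqref{gens} in which an ordering of the roots
is chosen, $p$ is any power series in the $z_r$, and $\Sym$ involves only these
permutations. The completion of $\Rc_\be(q)$ has the same description. Invertible factors
can be absorbed into $p$. The numerators in $\Omega_\ib$ which vanish at $x$ correspond to
the arrows pointing to the left in the chosen ordering.

Denote by $\Sc_\be\subset\Mc_\be$ the span of the functions $\{p\}_{\ib,0}$.
Proposition~\ref{prop:real} for the trivial module identifies $\Y^-$ with
$\Sc=\bigoplus_\be\Sc_\be$.

\begin{proof}[Proof of Corollary~\ref{cor:adm}]
Let $\delta$ be the Vandermonde product in the odd variables, divided by the product of the
differences $x_r-x_s$ over the pairs with $i_r\ne i_s$ and $b_{i_ri_s}\ne0$. Then
$\Sc_\be\subset\delta\La_\be$. If $x$ is admissible, the description above shows that
$\widehat\Mc=\delta\widehat\La$, with the relations generated by $\delta(B_r-1)$ for
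$r=1,\dots,d$. This identifies $V_x$ with the local algebra. If it is nonzero, then it is
a finite-dimensional complete intersection, and so its socle is one-dimensional. This
proves (i).

The relations allow us to reduce the index $k$ in \eqref{gens} to zero, so that $\Sc_\be$
maps onto $\Zc_\be(q)$. If the quiver has no oriented cycles, order the roots so that all
arrows point to the right. The expressions $\{p\}_{\ib,0}$ for this ordering already give
the whole of $\delta\widehat\La$, because every skew-symmetric series is a
skew-symmetrization. Thus the completion of $\Sc_\be$ is cyclic, which proves (ii).
\end{proof}

Let $\g=\osp_{2n+1|2m}$ with $m,n\geqslant1$. The shifted vector representation
$\CC^{2n+1|2m}(a)$ has the highest weight given by $\Psi_1(u)=(u-a-1)/(u-a)$ and
$\Psi_i(u)=1$ for $i>1$.

\begin{cor}\label{cor:vec}
Suppose that $a_j-a_{j'}\notin\frac12\ZZ$ for $j\ne j'$. For generic $q$, the transfer
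matrices on $\CC^{2n+1|2m}(a_1)\ot\dots\ot\CC^{2n+1|2m}(a_\ell)$ have a joint eigenbasis
which is labelled bijectively by the admissible solutions of \eqref{bae}, taken over
all $\be$.
\end{cor}

\begin{proof}
Take the sequence of colours $1,\dots,m+n,m+n,\dots,1$, and define roots by $x_1=a$ and
$x_{r+1}=x_r-b_{i_ri_{r+1}}$. Every step equals $\pm\frac12$. So two roots of the same
colour differ by an element of $\frac12+\ZZ$, and non-consecutive roots of adjacent colours
differ by an integer. As $b_{ii}\in\ZZ$ for $i<m+n$, the only arrows are $r+1\to r$.
Furthermore, $x_1$ is the only root at a zero or pole of the highest weight.

For each $a=a_j$ choose an initial segment of this sequence, possibly empty. This gives
$(2n+2m+1)^\ell$ configurations. Near each segment use the coordinates $y_1=x_1-a$ and
$y_{r+1}=x_{r+1}-x_r+b_{i_ri_{r+1}}$. Then $B_r=q_{i_r}^{-1}u_r\,y_{r+1}/y_r$, where $u_r$
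is an invertible function of all the coordinates and $y_{r+1}$ is omitted at the end of the
segment. The Bethe equations become
\[
y_r=\prod_{s\geqslant r}q_{i_s}^{-1}u_s,
\]
with the product taken within the segment. If all $q_i^{-1}$ are small, the implicit
function theorem gives a solution near the chosen configuration. It has all $y_r\ne0$ and
so is admissible.

The module $L(\Psi)$ with the product highest weight is a subquotient of the tensor
product. By Corollary~\ref{cor:adm} it contains $(2n+2m+1)^\ell$ independent eigenvectors.
Hence it is the whole tensor product, and there are no other admissible solutions. The set
of twists with this property is constructible and contains a nonempty set which is open in
the usual topology. So it contains a nonempty Zariski open set.
\end{proof}

\begin{example}
Let $\g=\sll_2$ and $\Psi(u)=(u+\frac12)^\ell/(u-\frac12)^\ell$ with $\ell\geqslant2$.
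Consider a configuration of distinct roots with $x_1=-\frac12$ and $x_2=\frac12$, whose
only arrow is $1\to2$. The module $\widehat\Mc$ is minimally generated by $1$ and
$w=(z_1-z_2)/z_2^\ell$. In its fibre at $x$ we have $(z_1/z_2)^\ell=1$, and $B_2$ is a
nonzero multiple of $w$. The relations in the fibre which come from the first two roots are
$B_2=1$ and $B_1B_2=B_2$. Hence $\Zc_\be(q)_x\ne0$ if and only if $B_s=1$ for $s>2$ and
\[
q_1^2=(-1)^\ell\prod_{s>2}\frac{(x_s+\frac12)(x_s+\frac32)}{(x_s-\frac12)(x_s-\frac32)}.
\]
For $q=1$ this is equivalent to the condition of Nepomechie and Wang~\cite{nw} for a
singular solution of the Heisenberg chain to be physical.
\end{example}

\section{Periodic boundary conditions}\label{sec:per}

From now on $\g$ is a simple Lie algebra. Put $\Mc=\bigoplus_\be\Mc_\be$ and consider the
Hochschild complex $C(q)$ of the twisted bimodule $V\ot\Y^-$ in weight $\la-\be$. Its terms
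are $C_l=(\Mc\ot\Sc^{\ot l})_\be$. They are finitely generated $\La_\be$-modules, the
differential is $\La_\be$-linear and polynomial in the $q_i^{-1}$, and
$H_0(C(q))=\Zc_\be(q)$.

The completion of $C_l$ at a point $x$ is a direct sum over the distributions of the roots
into blocks numbered $0,\dots,l$. Regard an element of a summand as a function of all the
variables, and multiply it by the factors $(x_r-x_s-b_{i_ri_s})/(x_r-x_s)$ for all $r$
lying in an earlier block than $s$. Then the face maps take the following form. Each face
but the last merges two neighbouring blocks by symmetrization. The last face multiplies by
the product of the $B_r$ over block $l$ and then merges this block with block $0$.

\begin{lem}\label{lem:cluster}
Let $x$ belong to the support of $H_*(C(q))$. Suppose that $x=x'\sqcup x''$, where the two
parts have no common values and are not joined by arrows, and no root in $x'$ is a zero or
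pole of the corresponding $\Psi_i$. Then
\begin{equation}\label{cluster}
\prod_{r\in x'}\Big(q_{i_r}^{-1}\Psi_{i_r}(x_r)\prod_{s\in x''}\ze_{i_ri_s}(x_r-x_s)\Big)=1.
\end{equation}
\end{lem}

\begin{proof}
The factors of $\Omega_\ib$ which link $x'$ with $x''$ are invertible, and so are the
functions $\Psi_{i_r}(x_r)$ with $r\in x'$. Hence the completion of $C_l$ equals
$C'_l\,\widehat\ot\,C''_l$, where $C'$ is built from the roots $x'$ with $\Psi=1$ and $C''$
is built from the roots $x''$. Each face is a product of two operators, which merge blocks
of $x'$ and of $x''$, respectively. For the last face they include the factors $B_r$ from
their own part of block $l$. Each operator depends symmetrically on the variables of the
other part, and is linear over the symmetric functions of its own part. So the two families
of operators commute, and the completed complex is the diagonal of the bisimplicial module
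$C'_l\,\widehat\ot\,C''_k$.

For fixed $k$, this is the $x'$-component of the Hochschild complex of $\Sc$, with scalars
extended, twisted by an automorphism $\theta$. This automorphism multiplies a function by
the product, over its variables $x_r$, of the expressions in brackets in \eqref{cluster}.
The twisting automorphism acts trivially on twisted Hochschild homology, since the Connes
operator is a homotopy between $\theta$ and $1$. On the $x'$-component, $\theta$ is
multiplication by the left hand side of \eqref{cluster}. If its value at $x$ is not $1$,
then $\theta-1$ is invertible and the complex is acyclic for every $k$. By the
Eilenberg--Zilber theorem the diagonal is then acyclic, a contradiction.
\end{proof}

Let $q_\ve$ be the twist $\nu\mapsto\exp(\ve\hgt\nu)$. It is regular for small $\ve\ne0$.

\begin{lem}\label{lem:inf}
Let $\mu=\la-\be$ be dominant. Take a sequence of numbers $\ve\to0$, possibly equal to zero,
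and an unbounded sequence of points $x$ in the supports of $H_*(C(q_\ve))$. Then
$\ve\sum_rx_r$ has a positive limit along a subsequence.
\end{lem}

\begin{proof}
After passing to a subsequence, we can split the roots into a bounded group $S_0$ and
nonempty groups $S_1,\dots,S_k$ tending to infinity, with $k\geqslant1$, so that differences
within a group are bounded and differences between groups tend to infinity. Let $\ga_c$ be
the sum of the $\al_{i_r}$ over $r\in S_c$, and pick a root $y_c\in S_c$.

Lemma~\ref{lem:cluster} applies to $x'=S_c$ for $c\geqslant1$. All factors in
\eqref{cluster} tend to $1$, so we may take logarithms:
\[
\ve\,|S_c|=\sum_{r\in S_c}\log\Psi_{i_r}(x_r)+\sum_{c'\ne c}L_{cc'},\qquad
L_{cc'}=\sum_{r\in S_c,\ s\in S_{c'}}\log\ze_{i_ri_s}(x_r-x_s).
\]
We have $\log\Psi_i(u)=(\la,\al_i)u^{-1}+O(u^{-2})$ and $y_cL_{c0}\to-(\ga_c,\ga_0)$. For
$c,c'\geqslant1$ we also have $L_{c'c}=-L_{cc'}$ and
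$(y_c-y_{c'})L_{cc'}\to-(\ga_c,\ga_{c'})$. Multiply the $c$-th equation by $y_c$ and add
the equations. With $\ga=\ga_1+\dots+\ga_k$ this gives
\[
\lim\ \ve\sum_rx_r=(\la-\ga_0,\ga)-\sum_{1\leqslant c<c'}(\ga_c,\ga_{c'})
=(\mu,\ga)+\tfrac12(\ga,\ga)+\tfrac12\sum_{c\geqslant1}(\ga_c,\ga_c)>0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:per}}

Lemma~\ref{lem:inf} with $\ve=0$ shows that the support of $H_*(C(1))$ is bounded. Being an
affine variety, it is finite. In particular, $\Zc_\be(1)$ is finite-dimensional.

We use the acyclicity lemma of Peskine and Szpiro~\cite{ps}. It states that a complex
$0\to K_d\to\dots\to K_0$ of finitely generated modules over a Noetherian local ring is
exact in positive degrees, provided that ${\rm depth}\,K_l\geqslant l$ and the homology in
positive degrees has finite length. The $l$-th term of the normalized complex $C(1)$ is a
direct sum of modules $\Mc_{\ga_0}\ot\Sc_{\ga_1}\ot\dots\ot\Sc_{\ga_l}$ with
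$\ga_1,\dots,\ga_l\ne0$. Each $\Sc_{\ga_c}$ is torsion-free over the polynomial algebra
$\La_{\ga_c}$, and $\bigotimes_c\La_{\ga_c}$ is finite over $\La_\be$. So this term has
depth at least $l$ at every point, and we conclude that $H_1(C(1))=0$.

It follows that the family $\Zc_\be(q_\ve)$ has no $\ve$-torsion. Near a point $x$ of the
finite support of $\Zc_\be(1)$ it is therefore free of finite rank over a small disc in
$\ve$. Thus exactly $\dim\Zc_\be(1)_x$ points of the spectrum of $\La_\be$ on
$\Zc_\be(q_\ve)\cong V_\mu$, counted with multiplicities, tend to $x$ as $\ve\to0$. All the
remaining points leave every bounded set.

To identify the bounded part, let $X_\ve$ be the operator by which $\sum_rx_r$ acts on
$V_\mu$. Up to an additive constant independent of $\ve$, it is induced by $\De(D)$.
Relation \eqref{twc} gives $(q^\al-1)\,v\ot f_\al\equiv f_\al v\ot1$, and so by \eqref{copD}
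\[
X_\ve=D+{\rm const}+\sum_{\al>0}\frac{\hgt\al}{\exp(\ve\hgt\al)-1}\,f_\al e_\al.
\]
Hence $\ve X_\ve$ tends to $\sum_{\al>0}f_\al e_\al$. By comparison with the Casimir element,
this limit is diagonalizable on $V_\mu$ and has kernel $V^+_\mu$.

Let $U_\ve$ be the spectral subspace of $\ve X_\ve$ for the eigenvalues tending to zero. It
is stable under $\La_\be$ and tends to $V^+_\mu$. By Lemma~\ref{lem:inf}, it is the sum of
those $V_x$ for which $x$ remains bounded. The transfer matrices depend continuously on
$\ve$, and their eigenvalues on $U_\ve$ are given by Theorem~\ref{thm:main}. The theorem
follows by taking the limit.
\qed

\section{A representation with degenerate spectrum}\label{sec:deg}

Here we prove Theorem~\ref{thm:deg}. For $\g=\sll_5$ we have $b_{ii}=1$ and
$b_{i,i+1}=-\frac12$. Put $w=2u$ and take
\begin{alignat*}{2}
\Psi_1&=\frac{(w+2)^2(w-2)}{w\,(w-4)^2},\qquad&
\Psi_2&=\frac{(w+5)^2(w-1)(w-5)^2}{(w+3)^2(w-7)^3},\\
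\Psi_3&=\frac{(w+4)(w+2)^2}{w^3},&
\Psi_4&=\frac{(w-1)^2}{(w-3)^2}.
\end{alignat*}
Each $\Psi_i$ is a product of fractions $(w-a)/(w-a')$, where $a'-a$ is a positive even
integer. So $\Psi_i(u)=P_i(u+1)/P_i(u)$ for monic polynomials $P_i$, and $V=L(\Psi)$ is
finite-dimensional by \cite{dr}.

Write $i_a$ for the root $a/2$ of colour $i$, and let $x$ consist of the twelve roots
\[
1_{-2},\ 1_0,\ 1_2,\ 1_4,\qquad 2_{-3},\ 2_1,\ 2_5,\qquad 3_{-2},\ 3_0,\ 3_4,\qquad
4_1,\ 4_3.
\]
Its quiver is the union of the triangle $1_0\to1_2\to2_1\to1_0$, whose arrows we call
$a,b,c$, and the spanning tree $\mathcal T$ formed by the paths
\begin{gather*}
2_1\to3_0,\qquad 1_0\leftarrow1_{-2}\to2_{-3}\leftarrow3_{-2}\to3_0,\\
1_2\to1_4\leftarrow2_5\to3_4\to4_3\leftarrow4_1\to3_0.
\end{gather*}
Since $3_0$ is a sink, the triangle is the only oriented cycle. For an arrow $e$ with tail
$t(e)$ and head $h(e)$, set $y_e=z_{t(e)}-z_{h(e)}$.

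The highest weight was chosen so that the order of the pole of $\Psi_{i_r}$ at each root is
the number $g_r$ of incoming arrows minus the number of outgoing arrows. Consequently, every
$B_r$ is an invertible power series times a homogeneous function of degree zero in the $z_s$.

The module $\widehat\Mc$ is generated by the homogeneous Laurent polynomials
\begin{equation}\label{mon}
\prod_{r\in S}z_r^{-g_r}\prod_{e\ \text{pointing left}}y_e,
\end{equation}
where an ordering of the roots is chosen and $S$ is an initial segment. Moving $S$ to the
end of the ordering and dropping the first product changes \eqref{mon} by
$\prod_{r\in S}B_r^{-1}$, up to an invertible factor. So this operation preserves the
degree. In any ordering some arrow of the triangle points left. Hence all generators have
degree at least one.

As the roots of each colour are distinct, no symmetrizations occur in the completion of the
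normalized complex $C(q)$. Its summands are submodules of $\widehat\Mc$ generated by some of
the elements \eqref{mon}. All faces but the last are inclusions, and the last is
multiplication by a product of the $B_r$. Therefore, the terms of order at least two form a
subcomplex. The quotient $\overline C(q)$ is a finite complex of finite-dimensional spaces
whose differential is polynomial in the $q_i^{-1}$. The space $H_0(\overline C(q))$ is a
quotient of $\Zc_\be(q)$ on which $\La_\be$ acts by evaluation at $x$. By
Theorem~\ref{thm:main}, it suffices to show that its dimension is at least two.

Specialize all $q_i^{-1}$ to zero and denote the resulting complexes by $C(\infty)$ and
$\overline C(\infty)$. The first computes ${\rm Tor}^{\Y^-}(V\ot\Y^-,\CC)$, and so it is
exact in positive degrees. Its completion is the product of its homogeneous components,
because the last face vanishes. Hence $\overline C(\infty)$ is also exact in positive
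degrees. The same then holds for generic $q$, with the same Euler characteristic. By
semicontinuity,
\[
\dim H_0(\overline C(q))\geqslant\dim H_0(\overline C(\infty))\qquad\text{for all }q.
\]
The space on the right is the span of the elements \eqref{mon} of degree one, modulo those
for which $S$ is a proper subset. We will construct two independent functionals on it.

For a Laurent polynomial $f$, let $\phi_a(f)$ be the coefficient of $\prod_rz_r^{-1}$ in
$f/\prod_{e\ne a}y_e$, where each $y_e^{-1}$ is expanded in nonnegative powers of
$v_e=z_{h(e)}/z_{t(e)}$. This is well defined, since the quiver without $a$ has no oriented
cycles. Suppose that $S$ in \eqref{mon} is proper. Choose $r\notin S$ such that every arrow
$e\ne a$ starting at $r$ ends in $S$. These arrows point left, so that their factors $y_e$
cancel. Only nonnegative powers of $z_r$ remain, and $\phi_a$ vanishes on this element. Thus
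$\phi_a$ is a functional on $H_0(\overline C(\infty))$. Define $\phi_b$ in the same way.

If $S$ contains all the roots, then the first product in \eqref{mon} equals
$\psi=\prod_{e\in\mathcal T}v_e^{-1}$. So $\psi y_a$, $\psi y_b$ and $\psi y_c$ are
generators of degree one, and their sum is zero. The number $\phi_a(\psi y_b)$ is the
coefficient of $\prod_rz_r^{-1}$ in
\[
\frac{1}{z_{t(c)}(1-v_c)}\ \prod_{e\in\mathcal T}\frac{1}{z_{h(e)}(1-v_e)}.
\]
All terms of this expansion have positive coefficients. One contribution is obtained by
taking $z_{t(c)}^{-1}$ from the first factor and, for each $e\in\mathcal T$, the inverse of
the variable at the endpoint of $e$ which is farther from $t(c)$ in the tree. Hence
$\phi_a(\psi y_b)>0$, and similarly $\phi_a(\psi y_c)>0$.

Thus the values of $\phi_a$ on $(\psi y_a,\psi y_b,\psi y_c)$ have signs $(-,+,+)$. By the
same argument the values of $\phi_b$ have signs $(+,-,+)$. The two functionals are linearly
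independent, which completes the proof.
\qed

\begin{remark}
In this example the non-admissible point $x$ lies in the spectrum for every regular twist.
So the admissible solutions need not account for the whole spectrum even for generic $q$.
We do not know whether they do so, for generic $q$, on all irreducible tensor products of
Kirillov--Reshetikhin modules. Our results in the periodic case are weaker than in the
twisted case in two respects. Theorem~\ref{thm:per} determines the multiplicities but not
the Jordan structure. Moreover, Lemma~\ref{lem:inf} uses the positivity of the invariant
form, and so the periodic orthosymplectic case is not settled here.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{ao} M. Aganagic and A. Okounkov, {\it Quasimap counts and Bethe eigenfunctions},
Mosc. Math. J. {\bf 17} (2017), 565--600.

\bibitem{aa} D. Arnaudon, J. Avan, N. Cramp\'e, A. Doikou, L. Frappat and E. Ragoucy,
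{\it Bethe ansatz equations and exact $S$ matrices for the $osp(M|2n)$ open super-spin
chain}, Nuclear Phys. B {\bf 687} (2004), 257--278.

\bibitem{clv} D. Chernyak, S. Leurent and D. Volin, {\it Completeness of Wronskian Bethe
equations for rational $\gl_{m|n}$ spin chains}, Comm. Math. Phys. {\bf 391} (2022),
969--1045.

\bibitem{dr} V. G. Drinfeld, {\it A new realization of Yangians and quantized affine
algebras}, Soviet Math. Dokl. {\bf 36} (1988), 212--216.

\bibitem{en} B. Enriquez, {\it On correlation functions of Drinfeld currents and shuffle
algebras}, Transform. Groups {\bf 5} (2000), 111--120.

\bibitem{ffr} B. Feigin, E. Frenkel and L. Rybnikov, {\it Opers with irregular singularity
and spectra of the shift of argument subalgebra}, Duke Math. J. {\bf 155} (2010), 337--363.

\bibitem{fjmm1} B. Feigin, M. Jimbo, T. Miwa and E. Mukhin, {\it Quantum toroidal $\gl_1$
and Bethe ansatz}, J. Phys. A {\bf 48} (2015), 244001.

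\bibitem{fjmm2} B. Feigin, M. Jimbo, T. Miwa and E. Mukhin, {\it Finite type modules and
Bethe ansatz equations}, Ann. Henri Poincar\'e {\bf 18} (2017), 2543--2579.

\bibitem{fh} E. Frenkel and D. Hernandez, {\it Baxter's relations and spectra of quantum
integrable models}, Duke Math. J. {\bf 164} (2015), 2407--2460.

\bibitem{gnw} N. Guay, H. Nakajima and C. Wendlandt, {\it Coproduct for Yangians of affine
Kac--Moody algebras}, Adv. Math. {\bf 338} (2018), 865--911.

\bibitem{hl} B. Huang and K. Lu, {\it Finite-dimensional irreducible representations of the
super Yangians of types B and D}, arXiv:2612.03857.

\bibitem{ir} A. Ilin and L. Rybnikov, {\it On classical limits of Bethe subalgebras in
Yangians}, Transform. Groups {\bf 26} (2021), 537--564.

\bibitem{lu} K. Lu, {\it Perfect integrability and Gaudin models}, SIGMA {\bf 16} (2020), 132.

\bibitem{mp} A. I. Molev, {\it A Drinfeld-type presentation of the orthosymplectic Yangians},
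Algebr. Represent. Theory {\bf 27} (2024), 469--494.

\bibitem{md} A. I. Molev, {\it Representations of the super-Yangian of type $D(n,m)$},
arXiv:2407.00076.

\bibitem{mr} A. Molev and E. Ragoucy, {\it Representations of the super-Yangian of type
$B(n,m)$}, arXiv:2311.12479.

\bibitem{mtv1} E. Mukhin, V. Tarasov and A. Varchenko, {\it Bethe algebra of homogeneous XXX
Heisenberg model has simple spectrum}, Comm. Math. Phys. {\bf 288} (2009), 1--42.

\bibitem{mtv2} E. Mukhin, V. Tarasov and A. Varchenko, {\it Spaces of quasi-exponentials and
representations of the Yangian $Y(\gl_N)$}, Transform. Groups {\bf 19} (2014), 861--885.

\bibitem{ne} A. Negu\c{t}, {\it Quiver moduli and quantum loop algebras}, arXiv:2509.20815.

\bibitem{nw} R. I. Nepomechie and C. Wang, {\it Algebraic Bethe ansatz for singular
solutions}, J. Phys. A {\bf 46} (2013), 325002.

\bibitem{ow} E. Ogievetsky and P. Wiegmann, {\it Factorized $S$-matrix and the Bethe ansatz
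for simple Lie groups}, Phys. Lett. B {\bf 168} (1986), 360--366.

\bibitem{ps} C. Peskine and L. Szpiro, {\it Dimension projective finie et cohomologie locale},
Publ. Math. IH\'ES {\bf 42} (1973), 47--119.

\bibitem{ry} L. Rybnikov, {\it A proof of the Gaudin Bethe Ansatz conjecture},
Int. Math. Res. Not. (2020), 8766--8785.

\end{thebibliography}

\end{document}
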